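\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{S}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\bm{W}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\vspace{2mm}\noindent\textbf{#1}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\conv}{conv}

\title{Markov Equilibria in Stochastic Games:\\ Beyond Finitely Many Factors}
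\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study discounted stochastic games with a continuum of states whose transition probabilities have densities with respect to a fixed measure. Stationary equilibria of such games exist under several sufficient conditions, and they fail to exist in an eight-player example of Levy and McLennan. We settle the two-player case: there is a game with two players, two actions each, that has no stationary equilibrium for any discount factor. The same game has no equilibrium in time-dependent Markov strategies. Our approach is to write all transition probabilities as mixtures of a common sequence of {\em factors}, as in the factor matrix model of robust Markov decision processes, and to follow the equilibrium recursion on the values of the factors. It leads to an exact criterion. If the factors satisfy a linear condition that we call {\em thinness}, then every game built on them has a stationary equilibrium. Otherwise, some game built on them has no Markov equilibrium. Thinness is strictly weaker than the decomposable coarser kernel condition of He and Sun. We end with a closed-form two-player game, with real-analytic data, that has no stationary equilibrium.
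\end{abstract}

\section{Introduction.}\label{sec:intro}
Stochastic games \citep{Shapley} describe several decision makers who jointly control a Markov chain, and they are a basic model of dynamic competition in economics. A discounted stochastic game has a set of players $[n]=\{1,\dots,n\}$, a standard Borel state space $\X$, and a compact metric action set $\A^{i}$ for each player. For each state $s$ and action profile $a\in\A=\A^{1}\times\dots\times\A^{n}$, it specifies rewards $r^{i}(s,a)$ and a probability measure $P_{sa}$ for the next state. The rewards are bounded, measurable in $s$ and continuous in $a$. The kernel $P$ is measurable in $s$ and continuous in $a$ for the total variation norm. A strategy assigns, measurably, a mixed action to each history. Given a discount factor $\lambda\in(0,1)$ and an initial state $s$, a strategy profile $\pi$ gives player $i$ the payoff
\[
R^{i}(\pi,s)=\E^{\pi}\left[\sum_{t=0}^{\infty}\lambda^{t}r^{i}(s_{t},a_{t})\;\bigg|\;s_{0}=s\right].
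\]
The profile is an {\em equilibrium from $s$} if no player can increase this payoff by switching to another strategy, and an {\em equilibrium} if this holds for every $s$. It is {\em Markov} if the mixed actions $\pi_{t}(s_{t})$ depend only on the period and the current state, and {\em stationary} if they depend only on the current state. Applications work almost exclusively with these two classes.

Stationary equilibria exist when there are finitely many states \citep{Fink,Takahashi}. With a continuum of states and deterministic transitions, even Markov equilibria can fail to exist \citep{Levy}. Most of the literature therefore assumes {\em absolute continuity}:
\begin{equation}\label{eq:AC}\tag{AC}
\text{there is a probability measure } m \text{ such that } P_{sa}\ll m \text{ for all }(s,a).
\end{equation}
Under \eqref{eq:AC}, several relaxations of the problem have solutions. There are stationary approximate equilibria \citep{Nowak85} and stationary equilibria with public randomization \citep{NR}. There are also history-dependent equilibria \citep{MP}, for which one period of memory is enough \citep{BD,JN}. Exact stationary equilibria have been obtained for special kernels: state-independent transitions \citep{PS}, mixtures of finitely many measures \citep{Nowak03}, and states with a noise coordinate \citep{Duggan}. \citet{HS} unify these results through their {\em decomposable coarser} kernels. In the other direction, \citet{LM}, correcting an example of \citet{Levy}, construct an eight-player game that satisfies \eqref{eq:AC} and has no stationary equilibrium.

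These results leave three questions about games satisfying \eqref{eq:AC}. Does every {\em two-player} game have a stationary equilibrium? Does every game have a {\em Markov} equilibrium? Which transition structures, exactly, guarantee existence? We know of no earlier answer to the first or the third question, and of no earlier counterexample for the second. Markov equilibria are studied by \citet{Chakrabarti}, who is sometimes quoted as establishing their existence whenever $m$ has no atom. Theorem~\ref{th:two} shows that no statement of that generality can hold.

We approach these questions with the factor model that \citet{GGC} use for robust Markov decision processes. There, each transition probability is a convex combination of common factors $w_{1},\dots,w_{r}$, the columns of a matrix $\W$. A value function $v$ then enters the dynamic program only through the vector $\bm{\beta}=\W^{\top}v$, and the recursion can be run on $\bm{\beta}$. With finitely many factors this is also the kernel of \citet{Nowak03}. We allow a sequence of factors, which captures every game satisfying \eqref{eq:AC}, and we ask how much of $v$ can be recovered from $\bm{\beta}$. If enough is lost, public randomization can be removed without changing $\bm{\beta}$. If not, we build a game in which the first nonzero entry of a centered version of $\bm{\beta}$ must move to a smaller index in every period, which is impossible.

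\head{Our Contributions.} We prove the following results.

\head{Two players and Markov strategies.} We construct a two-player game with two actions per player that satisfies \eqref{eq:AC} and has no Markov equilibrium, for any discount factor and from any initial state (Theorem~\ref{th:two}). Its transition densities can be taken uniformly as close to $1$ as desired. This answers the first two questions in the negative.

\head{An exact condition for existence.} We call a family of factors {\em thin} if a certain homogeneous linear system has a nonzero solution on every atomless set of states (Definition~\ref{def:thin}). All games built on a family have stationary equilibria if and only if all of them have Markov equilibria, if and only if the family is thin (Theorem~\ref{th:main}). Thin families strictly include those covered by the condition of \citet{HS}.

\head{The number of players matters.} For each $n$, we give a family of factors that guarantees stationary equilibria for $n$ players, but not Markov equilibria for $4n+6$ players (Corollary~\ref{cor:players}).

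\head{An explicit example.} We give a two-player game in closed form, with real-analytic data and with only one player controlling the transition at each state, that has no stationary equilibrium (Section~\ref{sec:example}). That section can be read on its own.

\section{Factor model for stochastic games.}\label{sec:model}
All sets and functions below are measurable, and $\ip{w}{f}=\int f\,dw$. A {\em factor family} is a sequence $\W=(w_{1},w_{2},\dots)$ of probability measures on $\X$, with repetitions allowed. We set
\[
\mu=\sum_{j\geq1}2^{-j}w_{j},\qquad \X_{c}=\{s\in\X\;|\;\mu(\{s\})=0\},\qquad \W^{\top}f=\big(\ip{w_{j}}{f}\big)_{j\geq1}.
\]
The measure $\mu$ is atomless on $\X_{c}$, and $\X\setminus\X_{c}$ is countable. Unless we say otherwise, ``a.e.'' and $\|\cdot\|_{\infty}$ refer to $\mu$.

A {\em $\W$-game} is a stochastic game in which every $P_{sa}$ lies in the closure, for the total variation norm, of the convex hull of the factors. Our counterexamples do not need the closure: they have $P_{sa}=\sum_{j}u^{j}_{sa}w_{j}$ with nonnegative coefficients summing to one. As in Proposition 2.1 of \citet{GGC}, the model is not a restriction once enough factors are allowed.

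\begin{proposition}\label{prop:general}
A stochastic game satisfies \eqref{eq:AC} if and only if it is a $\W$-game for some factor family $\W$.
\end{proposition}
\begin{proof}
In a $\W$-game, $P_{sa}\ll\mu$. Conversely, under \eqref{eq:AC} the measures $P_{sa}$ form a subset of the separable space $L^{1}(m)$. Take for $\W$ a dense sequence in this subset.
\end{proof}

The property of $\W$ that decides existence is the following.

\begin{definition}\label{def:thin}
The family $\W$ is {\em $n$-thin} if, for every $E\subseteq\X_{c}$ with $\mu(E)>0$ and all bounded functions $\rho^{1},\dots,\rho^{n}$, there is a bounded function $h$ that vanishes outside $E$, is not zero a.e., and satisfies
\[
\W^{\top}(h\rho^{i})=\bm{0},\quad\forall\;i\in[n].
\]
The family is {\em thin} if it is $n$-thin for every $n$.
\end{definition}

The word comes from \citet{KR}. Their condition, which governs Lyapunov's convexity theorem for infinitely many measures, is the case $n=1$, $\rho^{1}=1$.

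Many natural families are not even $1$-thin. One example is $w_{j}(ds)=js^{j-1}ds$ on $[0,1]$, because polynomials are dense in $L^{1}[0,1]$. Another is the family of Gaussian laws on $\R$ with unit variance and rational means, because convolution with a Gaussian is injective on $L^{1}[0,1]$.

To compare with \citet{HS}, let $m$ be a probability measure and $\G$ a sub-$\sigma$-algebra. A {\em $\G$-atom} is a set $D$ with $m(D)>0$ whose subsets all have the form $D\cap G$ with $G\in\G$, up to $m$-null sets. We say that $\W$ is {\em decomposable coarser} if, for some $(m,\G)$ without $\G$-atom and some finite $L$,
\begin{equation}\label{eq:coarser}
\frac{dw_{j}}{dm}=\sum_{l=1}^{L}q_{j,l}\,\kappa_{l},\quad\forall\;j\geq1,
\end{equation}
where all the functions are nonnegative and integrable and the $q_{j,l}$ are $\G$-measurable. A kernel satisfying the condition of \citet{HS} yields such a family in the proof of Proposition~\ref{prop:general}.

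\begin{proposition}\label{prop:relations}
\begin{enumerate}
\item A family with finitely many distinct factors is thin.
\item A decomposable coarser family is thin.
\item Some thin family is not decomposable coarser.
\item For every $n\geq1$, some $n$-thin family is not $(n+1)$-thin.
\end{enumerate}
\end{proposition}
The proof is in Appendix~\ref{app:relations}.

\section{Equilibrium conditions for the factor model.}\label{sec:conditions}
Fix a $\W$-game and a bounded function $v=(v^{1},\dots,v^{n}):\X\to\R^{n}$. The {\em stage game} $\Gamma(s,v)$ is the one-shot game with payoffs
\[
g^{i}(s,a;v)=r^{i}(s,a)+\lambda\ip{P_{sa}}{v^{i}},
\]
extended by expectation to the compact set $\Delta$ of profiles of independent mixed actions. Let $\EE(s,v)\subseteq\Delta$ be its set of Nash equilibria and $\NN(s,v)\subset\R^{n}$ the set of their payoff vectors. Both sets are nonempty and compact. The first part of the next lemma is where the factors come in. The other two parts are standard.

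\begin{lemma}\label{lem:conditions}
\begin{enumerate}
\item If $\W^{\top}v^{i}=\W^{\top}\tilde v^{i}$ for all $i$, then $\Gamma(s,v)=\Gamma(s,\tilde v)$ for every $s$.
\item If $\pi(s)\in\EE(s,v)$ and $v(s)=g(s,\pi(s);v)$ for every $s$, then $\pi$ is a stationary equilibrium.
\item Suppose that the action sets are finite and that $P_{sa}\geq\mu/2$ for all $(s,a)$. Let $\pi$ be a Markov profile that is an equilibrium from some initial state, and let $v_{t}(s)$ be its payoff vector when play starts from $s$ in period $t$, discounted to period $t$. Then for each $t\geq1$ we have $v_{t}(s)=g(s,\pi_{t}(s);v_{t+1})$ for every $s$, and $\pi_{t}(s)\in\EE(s,v_{t+1})$ for a.e.\ $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The measures $w$ with $\ip{w}{v^{i}-\tilde v^{i}}=0$ form a closed convex set that contains the factors. It therefore contains every $P_{sa}$.

2. When the other players follow $\pi$, player $i$ faces a discounted Markov decision process. The function $v^{i}$ is a bounded solution of its Bellman equation, and $\pi^{i}$ attains the maximum. Iterating the equation shows that every strategy earns at most $v^{i}$ and that $\pi^{i}$ earns $v^{i}$.

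3. The equality is the recursion for the payoffs of a Markov profile. Suppose that the inclusion fails on a set of positive measure. Then one player has one action that is a strict improvement in $\Gamma(s,v_{t+1})$ for all $s$ in a set $B$ with $\mu(B)>0$. Let that player use this action in period $t$ when $s_{t}\in B$, and follow $\pi$ otherwise. The event $s_{t}\in B$ has probability at least $\mu(B)/2$, so the deviation is profitable.
\end{proof}

\section{Stationary equilibria for thin factor families.}\label{sec:existence}
This section contains the positive half of our criterion.

\begin{theorem}\label{th:existence}
If $\W$ is $n$-thin, then every $n$-player $\W$-game has a stationary equilibrium.
\end{theorem}

We follow the plan of \citet{Nowak03} and \citet{HS}: solve the convexified problem of \citet{NR}, then remove the convexification. The first step is the next lemma, which we prove in Appendix~\ref{app:relaxed} for completeness. The second step uses the extreme point argument of \citet{Lindenstrauss} and \citet{KR}.

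Choose $C$ with $|r^{i}|\leq(1-\lambda)C$ for all $i$. Let $\V$ be the set of $v\in L^{2}(\mu;\R^{n})$ with $\|v^{i}\|_{\infty}\leq C$ for all $i$. It is convex, and it is compact and metrizable in the weak topology.

\begin{lemma}\label{lem:relaxed}
\begin{enumerate}
\item For $v\in\V$, the correspondence $\EE(\cdot,v)$ has a measurable selection. If $f(s)\in\conv\NN(s,v)$ a.e., then there are measurable selections $\sigma_{0},\dots,\sigma_{n}$ of $\EE(\cdot,v)$ and measurable weights $\alpha_{0},\dots,\alpha_{n}\geq0$ with sum one such that $f(s)=\sum_{k}\alpha_{k}(s)\,g(s,\sigma_{k}(s);v)$ a.e.
\item There is $v\in\V$ with $v(s)\in\conv\NN(s,v)$ for a.e.\ $s\in\X_{c}$ and $v(s)\in\NN(s,v)$ for all $s\notin\X_{c}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:existence}]
Take $v$ from part 2 of Lemma~\ref{lem:relaxed}. Let $\mathcal{F}$ be the set of $f\in\V$ such that
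\[
f=v\text{ on }\X\setminus\X_{c},\qquad f(s)\in\conv\NN(s,v)\text{ a.e.},\qquad \W^{\top}f^{i}=\W^{\top}v^{i},\;\forall\;i\in[n].
\]
This set contains $v$ and is convex and norm closed, hence weakly compact. By the Krein--Milman theorem it has an extreme point $f$. Write $f=\sum_{k}\alpha_{k}g_{k}$ as in Lemma~\ref{lem:relaxed}, with $g_{k}(s)=g(s,\sigma_{k}(s);v)$.

Fix $k$ and let $\rho=\alpha_{k}(g_{k}-f)$, a bounded function with $n$ components. Both
\[
f+\rho=(1-\alpha_{k})f+\alpha_{k}g_{k}\quad\text{and}\quad f-\rho=\alpha_{k}^{2}g_{k}+(1+\alpha_{k})\sum_{l\neq k}\alpha_{l}g_{l}
\]
are convex combinations of $g_{0},\dots,g_{n}$. Suppose that $E=\{s\in\X_{c}\;|\;\rho(s)\neq0\}$ has positive measure. Take $h$ from Definition~\ref{def:thin}, scaled so that $|h|\leq1$. Then $f+h\rho$ and $f-h\rho$ are distinct elements of $\mathcal{F}$, which contradicts the choice of $f$. Hence, for a.e.\ $s\in\X_{c}$, we have $g_{k}(s)=f(s)$ whenever $\alpha_{k}(s)>0$.

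For $s\in\X_{c}$, let $\pi(s)=\sigma_{k}(s)$, where $k$ is the least index with $\alpha_{k}(s)>0$. For the countably many other states, let $\pi(s)\in\EE(s,v)$ have payoff $v(s)$. Define $v^{*}(s)=g(s,\pi(s);v)$ for every $s$. Then $v^{*}=f$ a.e., so $v^{*}$ and $v$ have the same factor values. By part 1 of Lemma~\ref{lem:conditions}, $\Gamma(s,v^{*})=\Gamma(s,v)$ for every $s$. Part 2, applied to $(\pi,v^{*})$, finishes the proof.
\end{proof}

\section{Two-player games without Markov equilibrium.}\label{sec:two}
We turn to the two-player counterexample. It can be built on any family that is not $1$-thin, such as the polynomial or Gaussian families of Section~\ref{sec:model}.

\begin{theorem}\label{th:two}
Suppose that $\W$ is not $1$-thin, and let $\epsilon\in(0,1/20]$. There is a two-player $\W$-game, with two actions per player and with $(1-2\epsilon)\mu\leq P_{sa}\leq(1+2\epsilon)\mu$ for all $(s,a)$, such that for every $\lambda\in(0,1)$ and every initial state, no Markov profile is an equilibrium from that state.
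\end{theorem}

The first two subsections prepare the tools, in a form that also serves in Section~\ref{sec:main}.

\subsection{A recursion on the factor values.}\label{sec:recursion}
For a sequence $\bm{c}=(c_{j})_{j\geq1}$ in $[-1,1]$, define
\[
Q(\bm{c})=\mu+\epsilon\sum_{j}2^{-j}c_{j}(w_{j}-\mu)=\sum_{j}2^{-j}\Big(1+\epsilon c_{j}-\epsilon\sum_{l}2^{-l}c_{l}\Big)w_{j}.
\]
This is a mixture of the factors, and it lies between $(1-2\epsilon)\mu$ and $(1+2\epsilon)\mu$. Our games have $|r^{i}|\leq2$ and $P_{sa}=Q(\bm{c}(s,a))$, so they are specified by the rewards and the coefficients $\bm{c}(s,a)$. Let $\psi_{j}=dw_{j}/d\mu-1$, and define the {\em centered factor values} of a bounded function $f$ by
\[
\beta_{j}(f)=\lambda\epsilon2^{-j}\big(\ip{w_{j}}{f}-\ip{\mu}{f}\big)=\lambda\epsilon2^{-j}\int f\psi_{j}\,d\mu .
\]
They vanish on constant functions, and
\begin{equation}\label{eq:beta}
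\lambda\ip{Q(\bm{c})}{f}=\lambda\ip{\mu}{f}+\sum_{j}c_{j}\beta_{j}(f),\qquad\sum_{j}|\beta_{j}(f)|\leq2\epsilon\|f\|_{\infty}.
\end{equation}

Suppose that a Markov profile $\pi$ is an equilibrium of such a game from some initial state. Put $f^{i}_{t}=v^{i}_{t}-\lambda\ip{\mu}{v^{i}_{t+1}}$ for $t\geq1$. By \eqref{eq:beta} and part 3 of Lemma~\ref{lem:conditions}, $f_{t}(s)$ is the payoff vector of $\pi_{t}(s)$ in the one-shot game with payoffs
\begin{equation}\label{eq:stage}
r^{i}(s,a)+\sum_{j}c_{j}(s,a)\,\beta_{j}(f^{i}_{t+1}),
\end{equation}
and $\pi_{t}(s)$ is a Nash equilibrium of this game for a.e.\ $s$. The finite number $M=\sup_{i,t}\|f^{i}_{t}\|_{\infty}$ satisfies $M\leq2+2\epsilon M$. Thus $M\leq20/9$, and
\begin{equation}\label{eq:small}
\sum_{j}|\beta_{j}(f^{i}_{t})|<1/4,\quad\forall\;i,\;\forall\;t\geq1.
\end{equation}

When thinness fails, the centered factor values detect every nonzero function on some set of states.

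\begin{lemma}\label{lem:detect}
Suppose that $\W$ is not $n$-thin. There are $E\subseteq\X_{c}$ with $\mu(E)>0$ and functions $\rho^{1},\dots,\rho^{n}$ with values in $[-1,1]$ such that, for every bounded $h$ vanishing outside $E$,
\[
\beta_{j}(h\rho^{i})=0\text{ for all }i,j\quad\Longrightarrow\quad h=0\text{ a.e.}
\]
If $n=1$, we may take $\rho^{1}=1$. These choices do not depend on $\lambda$.
\end{lemma}
\begin{proof}
Let $E_{0}$ and $\rho^{1},\dots,\rho^{n}$ violate Definition~\ref{def:thin}. They still do so if we rescale the $\rho^{i}$, or replace $E_{0}$ by a subset of positive measure. If $n=1$, then $\rho^{1}$ is not zero a.e.\ on $E_{0}$, and we shrink $E_{0}$ so that $|\rho^{1}|$ is bounded away from zero on it. Multiplication by $\rho^{1}$ is then a bijection of $L^{\infty}(E_{0})$, so we may replace $\rho^{1}$ by $1$.

Let $\mathcal{K}$ be the space of $h\in L^{\infty}(E_{0})$ with $\ip{w_{j}}{h\rho^{i}}=\ip{\mu}{h\rho^{i}}$ for all $i,j$. The map $h\mapsto(\ip{\mu}{h\rho^{i}})_{i\in[n]}$ is injective on $\mathcal{K}$, so $\dim\mathcal{K}\leq n$. Split $E_{0}$ into $n+1$ sets of positive measure. Nonzero functions with disjoint supports are linearly independent, so one of these sets supports no nonzero element of $\mathcal{K}$. Take it as $E$.
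\end{proof}

\subsection{Shifting the first nonzero factor value.}
The next lemma is the core of the construction. It supplies coefficients under which a player is almost never indifferent, and under which the best reply is invisible to one more factor value than the signal that caused it.

\begin{lemma}\label{lem:shift}
Let $T\subseteq\X_{c}$ have positive measure, and let $\phi_{1},\phi_{2},\dots$ be integrable on $T$. There are functions $\zeta_{1},\zeta_{2},\dots:T\to[-1,1]$ with the following property. If $\bm{\gamma}\neq\bm{0}$ is an absolutely summable sequence whose first nonzero entry has index $k$, then $Z=\sum_{j}\gamma_{j}\zeta_{j}$ satisfies
\begin{enumerate}
\item $Z\neq0$ a.e.\ on $T$;
\item $\int_{T}\sign(Z)\,\phi_{j}\,d\mu=0$ for all $j\leq k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Normalize $\mu$ so that $T$ is a probability space. ``Uniform'' will mean uniformly distributed on $[0,1]$. We first show that if $X$ is uniform and $\phi$ is integrable, then some function $Y$ of $X$ is uniform and satisfies $\E[\phi\,|\,Y]=\E[\phi]$.

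By Lyapunov's convexity theorem, every set in $\sigma(X)$ splits into two sets in $\sigma(X)$, each carrying half of its probability and half of its integral of $\phi$. Split $T$ in this way, then split both halves, and so on. Let the $l$-th binary digit of $Y$ record the half chosen at step $l$. Then $Y$ is uniform, and $\E[\phi\,\bm{1}_{\{Y\in I\}}]=|I|\,\E[\phi]$ for every dyadic interval $I$, hence for every Borel set $I$. This proves the claim.

Since $T$ is atomless, it carries a uniform variable $X_{0}$. Given $X_{j-1}$, let $Y_{j}$ be a uniform function of $X_{j-1}$ with $\E[\phi_{j}\,|\,Y_{j}]=\E[\phi_{j}]$. The odd and the even binary digits of $Y_{j}$ define two independent uniform variables $\xi_{j}$ and $X_{j}$. Set $\zeta_{j}=2\xi_{j}-1$.

The sequence $(\zeta_{l})_{l>j}$ is a function of $X_{j}$, so it is independent of $\zeta_{j}$. As this holds for all $j$, the $\zeta_{j}$ are independent and uniformly distributed on $[-1,1]$. The variable $Z$ is the sum of $\gamma_{k}\zeta_{k}$ and an independent variable, so its law has no atom. This gives the first statement.

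The law of $Z$ is symmetric, so $\E[\sign Z]=0$. For $j\leq k$, the sequence $(\zeta_{l})_{l\geq k}$ is a function of $Y_{j}$, and so is $Z$. Therefore $\E[\phi_{j}\sign Z]=\E[\phi_{j}]\,\E[\sign Z]=0$.
\end{proof}

\subsection{The game.}
Take $E$ from Lemma~\ref{lem:detect} with $n=1$ and $\rho^{1}=1$. Partition it into sets $T,U_{1},U_{2},\dots$ of positive measure. On $T$, take the functions $\zeta_{j}$ of Lemma~\ref{lem:shift} for $\phi_{j}=\psi_{j}$. On each $U_{j}$, take a function $\theta$ that is uniformly distributed on $[-1,1]$ under the normalized restriction of $\mu$. From now on, $a\in\{-1,1\}$ denotes the action of player 1 and $b\in\{-1,1\}$ that of player 2. With $\bm{e}_{j}$ the $j$-th unit sequence, the game is as follows.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{llccc}
\hline
State & Actions & $r^{1}$ & $r^{2}$ & $\bm{c}$\\
\hline
$s\in T$ & any & $b$ & $ab-1$ & $\frac{a-b}{2}\,(\zeta_{j}(s))_{j\geq1}$\\
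$s\in U_{j}$ & $b=1$ (``alarm'') & $1$ & $-\theta(s)^{2}$ & $\theta(s)\,\bm{e}_{j}$\\
$s\in U_{j}$ & $b=-1$ & $0$ & $0$ & $\bm{0}$\\
$s\notin E$ & any & $0$ & $0$ & $\bm{0}$\\
\hline
\end{tabular}
\end{center}
On $T$, player 2 tries to match player 1, and loses when player 1 randomizes. On the sets $U_{j}$, she reacts to such losses by raising the alarm, and this changes the payoff of player 1.

\begin{proof}[Proof of Theorem~\ref{th:two}]
Suppose that a Markov profile is an equilibrium from some state, and define $f_{t}$ as in Section~\ref{sec:recursion}. Each $f^{i}_{t}$ vanishes outside $E$. By Lemma~\ref{lem:detect},
\begin{equation}\label{eq:detect}
\beta_{j}(f^{i}_{t})=0\text{ for all }j\quad\Longrightarrow\quad f^{i}_{t}=0\text{ a.e.}
\end{equation}
We first solve the games \eqref{eq:stage}. All statements about states hold a.e.

For $s\in T$, let $Z^{i}_{t}(s)=\sum_{j}\beta_{j}(f^{i}_{t+1})\zeta_{j}(s)$, so that $|Z^{i}_{t}|<1/4$ by \eqref{eq:small}. The two payoffs are
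\[
b+\tfrac{a-b}{2}\,Z^{1}_{t}\qquad\text{and}\qquad ab-1+\tfrac{a-b}{2}\,Z^{2}_{t}.
\]
If $Z^{1}_{t}\neq0$, then $a=\sign Z^{1}_{t}$ is strictly dominant, and $b=a$ is the only best reply. Hence
\begin{equation}\label{eq:T1}
Z^{1}_{t}(s)\neq0\quad\Longrightarrow\quad f^{1}_{t}(s)=\sign Z^{1}_{t}(s)\;\text{ and }\;f^{2}_{t}(s)=0.
\end{equation}
If $f^{1}_{t}(s)=0$, then $Z^{1}_{t}(s)=0$ by \eqref{eq:T1}, so $b$ has mean zero. The actions are independent, so $ab$ has mean zero too, and $f^{2}_{t}(s)\leq-3/4$. In particular,
\begin{equation}\label{eq:T2}
(f^{1}_{t}(s),f^{2}_{t}(s))\neq(0,0)\text{ on }T.
\end{equation}

For $s\in U_{j}$, let $p_{t}(s)$ be the probability of the alarm. Player 2 gets $\theta\beta_{j}(f^{2}_{t+1})-\theta^{2}$ from the alarm and $0$ otherwise. Thus
\begin{equation}\label{eq:U}
f^{1}_{t}=p_{t}\cdot\big(1+\theta\beta_{j}(f^{1}_{t+1})\big),\qquad f^{2}_{t}=\max\big\{0,\;\theta\beta_{j}(f^{2}_{t+1})-\theta^{2}\big\}.
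\end{equation}
By \eqref{eq:small}, $f^{1}_{t}(s)=0$ if and only if $p_{t}(s)=0$.

\head{Step 1: $f^{1}_{t}$ is never the zero function.} Suppose that $f^{1}_{t}=0$ a.e.\ for some $t\geq1$. By \eqref{eq:T1}, $Z^{1}_{t}=0$ a.e.\ on $T$. By part 1 of Lemma~\ref{lem:shift}, $\beta_{j}(f^{1}_{t+1})=0$ for all $j$.

Moreover, $p_{t}=0$ a.e.\ on each $U_{j}$. So $\theta\beta_{j}(f^{2}_{t+1})\leq\theta^{2}$ for Lebesgue-almost every $\theta\in[-1,1]$, which forces $\beta_{j}(f^{2}_{t+1})=0$. By \eqref{eq:detect}, both $f^{1}_{t+1}$ and $f^{2}_{t+1}$ vanish a.e. This contradicts \eqref{eq:T2} in period $t+1$.

By \eqref{eq:detect} again, we can now define, for every $t\geq1$, the positive integer
\[
k_{t}=\min\{j\;|\;\beta_{j}(f^{1}_{t})\neq0\}.
\]

\head{Step 2: the alarm is never raised.} By Step 1 and Lemma~\ref{lem:shift}, $Z^{1}_{t}\neq0$ a.e.\ on $T$ for every $t\geq1$. By \eqref{eq:T1}, $f^{2}_{t}=0$ on $T$. Then \eqref{eq:U} and \eqref{eq:beta} give $\|f^{2}_{t}\|_{\infty}\leq2\epsilon\|f^{2}_{t+1}\|_{\infty}$. These norms are bounded, so they are all zero. The alarm therefore pays $-\theta^{2}<0$, and $p_{t}=0$ a.e. It follows that
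\[
f^{1}_{t}=\bm{1}_{T}\cdot\sign Z^{1}_{t}\quad\text{a.e.},\quad\forall\;t\geq1.
\]

\head{Step 3: infinite descent.} Apply part 2 of Lemma~\ref{lem:shift} with $\gamma_{j}=\beta_{j}(f^{1}_{t+1})$. It gives $\beta_{j}(f^{1}_{t})=0$ for all $j\leq k_{t+1}$, that is, $k_{t}>k_{t+1}$. So $k_{1}>k_{2}>\cdots$ is an infinite decreasing sequence of positive integers, a contradiction.
\end{proof}

\begin{remark}
The game is close to several classes in which equilibria exist. Its kernel is uniformly close to the state-independent kernel $\mu$. Its transitions are additive in the two actions, and the term $ab$ in $r^{2}$ is its only departure from the additive structure of \citet{HPRV}. Every finite-horizon truncation has a Markov equilibrium, by backward induction. Finally, a public fair coin in each period restores a stationary equilibrium: on $T$ both players follow the coin, and the alarm is never raised.
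\end{remark}

\section{Thinness is necessary and sufficient.}\label{sec:main}
Theorem~\ref{th:two} does not cover families that are $1$-thin without being thin, and such families exist by Proposition~\ref{prop:relations}. With more players, we can treat all of them.

\begin{theorem}\label{th:main}
Let $\W$ be a factor family and fix $\lambda\in(0,1)$. The following statements are equivalent.
\begin{enumerate}
\item $\W$ is thin.
\item Every $\W$-game has a stationary equilibrium.
\item Every $\W$-game with two actions per player has a Markov equilibrium.
\end{enumerate}
More precisely, if $\W$ is not $n$-thin, then some $\W$-game with $4n+2$ players and two actions per player has no Markov equilibrium, for any discount factor and from any initial state.
\end{theorem}
\begin{proof}
Statement 1 implies statement 2 by Theorem~\ref{th:existence}, and statement 2 implies statement 3. It remains to prove the last sentence. As in \citet{LM}, we use auxiliary players to carry continuation values into the stage game. We work in the setting of Section~\ref{sec:recursion} with $\epsilon=1/20$.

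\head{Construction.} Take $E$ and $\rho^{1},\dots,\rho^{n}$ from Lemma~\ref{lem:detect}, and put $\rho^{n+i}=\rho^{i}$ for $i\in[n]$. Number the pairs $(l,j)$, for $l\in[2n]$ and $j\geq1$, by a bijection $\iota$ onto the positive integers. Apply Lemma~\ref{lem:shift} on $T=E$ with $\phi_{\iota(l,j)}=\rho^{l}\psi_{j}$.

There are two main players, with actions $a$ and $b$. For each $l\in[2n]$ there is an {\em observer}, with action $o_{l}$, and a {\em partner}, with action $p_{l}$. All actions are in $\{-1,1\}$. Outside $E$, all rewards and coefficients are zero. On $E$:
\begin{itemize}
\item the main players receive $\frac{a}{2n}\sum_{l}p_{l}$ and $ab$, respectively;
\item observer $l$ receives $h_{l}\,\rho^{l}(s)-o_{l}p_{l}$, where $h_{l}=a$ for $l\leq n$ and $h_{l}=(1-ab)/2$ for $l>n$;
\item partner $l$ receives $o_{l}p_{l}$;
\item the coefficients are $c_{j}=\frac{1}{2n}\sum_{l}o_{l}\,\zeta_{\iota(l,j)}(s)$.
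\end{itemize}

\head{The stage games.} Suppose that a Markov profile is an equilibrium from some state. Let $f^{l}_{t}$ be the function of Section~\ref{sec:recursion} for observer $l$, and set
\[
\gamma_{t,\iota(l,j)}=\frac{\beta_{j}(f^{l}_{t})}{2n},\qquad Z_{t,l}=\sum_{j}\gamma_{t+1,\iota(l,j)}\,\zeta_{\iota(l,j)},\qquad Z_{t}=\sum_{l}Z_{t,l}.
\]
By \eqref{eq:small}, $\bm{\gamma}_{t}$ is absolutely summable and $|Z_{t,l}|<1$. We use bars for mean actions in period $t$ at a state $s\in E$.

In the game \eqref{eq:stage}, the coefficient of $\bar o_{l}$ in the payoff of observer $l$ is $Z_{t,l}-\bar p_{l}$. The coefficient of $\bar p_{l}$ in the payoff of partner $l$ is $\bar o_{l}$. If $\bar o_{l}>0$, then $\bar p_{l}=1$, and the only best reply is $\bar o_{l}=-1$, a contradiction. The case $\bar o_{l}<0$ is symmetric. So $\bar o_{l}=0$, the observer is indifferent, and $\bar p_{l}=Z_{t,l}$. In particular every $c_{j}$ and every $o_{l}p_{l}$ has mean zero, and a.e.
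\begin{equation}\label{eq:observers}
f^{i}_{t}=\bm{1}_{E}\,\bar a\,\rho^{i},\qquad f^{n+i}_{t}=\bm{1}_{E}\,\tfrac{1-\bar a\bar b}{2}\,\rho^{i},\qquad\forall\;i\in[n].
\end{equation}

\head{Infinite descent.} If $\bm{\gamma}_{t}=\bm{0}$, then \eqref{eq:observers} and Lemma~\ref{lem:detect} give both $\bar a=0$ and $\bar a\bar b=1$ a.e.\ on $E$, which is absurd. So for every $t\geq1$ the sequence $\bm{\gamma}_{t}$ has a first nonzero entry, with index $k_{t}$.

By Lemma~\ref{lem:shift}, $Z_{t}\neq0$ a.e.\ on $E$. The main players do not affect the transitions, and $\sum_{l}\bar p_{l}=Z_{t}$, so they play $a=b=\sign Z_{t}$. By \eqref{eq:observers}, each $f^{l}_{t}$ equals either $\bm{1}_{E}\,\rho^{l}\sign Z_{t}$ or zero. Part 2 of Lemma~\ref{lem:shift} shows that the first $k_{t+1}$ entries of $\bm{\gamma}_{t}$ vanish. Thus $k_{t}>k_{t+1}$ for all $t\geq1$, which is impossible.
\end{proof}

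Combining Theorems~\ref{th:existence} and~\ref{th:main} with the last part of Proposition~\ref{prop:relations} gives the following.

\begin{corollary}\label{cor:players}
For every $n\geq1$ there is a factor family $\W$ such that every $n$-player $\W$-game has a stationary equilibrium, while some $\W$-game with $4n+6$ players has no Markov equilibrium.
\end{corollary}

\section{An explicit example.}\label{sec:example}
The coefficients given by Lemma~\ref{lem:shift} are only measurable. We now show that, for stationary equilibria, regularity of the data does not help in the two-player case. Here analyticity makes indifference a null event. \citet{Levy} uses a highly irregular function for a similar purpose.

\head{Problem setup.} Let $U=[0,1/3]$, $T=[2/3,1]$ and $I=U\cup T$. The states are the points of $I$ and an absorbing state $\partial$ with zero rewards. The actions are $a,b\in\{-1,1\}$. To {\em stop} is to move to $\partial$. To {\em continue} from $s$ is to move to $s'\in I$ with Lebesgue density $e^{ss'}/8$, and to $\partial$ with the remaining probability. The probability of staying in $I$ is at most $e/12<1/4$.
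\begin{itemize}
\item At $s\in T$, the rewards are $(b,\;ab-1)$. The game stops if $a=1$ and continues if $a=-1$.
\item At $s\in U$, if $b=1$, the rewards are $(1,\;-s)$ and the game stops. If $b=-1$, the rewards are $(0,0)$ and the game continues.
\end{itemize}
Expanding $e^{ss'}$ shows that the factors are the point mass at $\partial$ and the laws on $I$ with densities proportional to $1,s',s'^{2},\dots$ In this section, ``a.e.'' and $\|\cdot\|_{\infty}$ refer to Lebesgue measure on $I$.

\begin{proposition}\label{prop:example}
For every $\lambda\in(0,1)$, this game has no stationary equilibrium.
\end{proposition}
\begin{proof}
Let $(v^{1},v^{2})$ be the payoffs of a stationary equilibrium. No deviation in period $0$ is profitable, so the profile is a Nash equilibrium of the stage game at every state. The value of continuing for player $i$ is
\[
G^{i}(s)=\frac{\lambda}{8}\int_{I}e^{ss'}v^{i}(s')\,ds',\qquad|G^{i}(s)|\leq\tfrac14\|v^{i}\|_{\infty}.
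\]
Since $|r^{1}|\leq1$, we get $\|v^{1}\|_{\infty}\leq4/3$ and $|G^{1}|\leq1/3$. Since $r^{2}\leq0$, we have $v^{2}\leq0$ and $G^{2}\leq0$.

Suppose first that $v^{1}=0$ a.e. Then $G^{1}=0$, so at a.e.\ state of $T$ the action $b$ has mean zero and $v^{2}\leq-1$. Hence $G^{2}\leq-\lambda/24$ on $I$. At each $s\in U$ with $s<\lambda/24$, player 2 strictly prefers to stop, and $v^{1}(s)=1$. This is a contradiction.

So the moments $m_{j}=\int_{I}s^{j}v^{1}(s)\,ds$, $j\geq0$, are not all zero. The entire function $G^{1}(s)=\frac{\lambda}{8}\sum_{j}m_{j}s^{j}/j!$ then has finitely many zeros in $I$, and
\[
J:=\int_{I}v^{1}G^{1}=\frac{\lambda}{8}\sum_{j}\frac{m_{j}^{2}}{j!}>0.
\]
Let $s\in T$. If $G^{1}(s)>0$, then $a=b=-1$ and $(v^{1},v^{2})=(-1+G^{1},G^{2})$. If $G^{1}(s)<0$, then $a=b=1$ and $(v^{1},v^{2})=(1,0)$. Thus $v^{1}G^{1}<0$ and $|v^{2}|\leq|G^{2}|$ a.e.\ on $T$.

On $U$ we have $v^{2}=\max\{-s,G^{2}\}$, so $|v^{2}|\leq|G^{2}|$ there as well. It follows that $\|v^{2}\|_{\infty}\leq\frac14\|v^{2}\|_{\infty}$, and hence $G^{2}=0$. Player 2 therefore continues at every $s\in U\setminus\{0\}$, and $v^{1}=G^{1}$ at these states. By the Cauchy--Schwarz inequality, $G^{1}(s)^{2}\leq\frac{\lambda}{8}e^{s^{2}}J\leq J$ on $I$. We obtain
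\[
J=\int_{T}v^{1}G^{1}+\int_{U}(G^{1})^{2}<\frac{J}{3},
\]
which contradicts $J>0$.
\end{proof}

\section{Conclusion.}
Absolute continuity of the transitions guarantees neither stationary nor Markov equilibria, even with two players and two actions each. Writing the kernel as a mixture of factors identifies what does guarantee them. When the map from value functions to factor values is far enough from injective, in the sense of thinness, public randomization can always be removed. In every other case, some game on the same factors has no Markov equilibrium. Our criterion is exact when the number of players is unrestricted, and we have not determined the exact condition for a fixed number of players. For two players it lies between $2$-thinness, which is sufficient, and $1$-thinness, which is necessary.

\appendix
\section{Proof of Proposition~\ref{prop:relations}.}\label{app:relations}
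\head{Statement 1.} Definition~\ref{def:thin} imposes finitely many linear equations on the infinite-dimensional space $L^{\infty}(E)$.

\head{Statement 2.} We use the conditional form of Lyapunov's theorem \citep{DE}, on which \citet{HS} also rely. It states that if there is no $\G$-atom, then for every integrable $F:\X\to\R^{d}$ and every set $E$ there is $E'\subseteq E$ with
\begin{equation}\label{eq:halving}
\E_{m}[F\bm{1}_{E'}\,|\,\G]=\tfrac12\,\E_{m}[F\bm{1}_{E}\,|\,\G].
\end{equation}
Apply it to $F=(\rho^{i}\kappa_{l})_{i,l}$, and let $h=\bm{1}_{E'}-\frac12\bm{1}_{E}$. Then $|h|=1/2$ on $E$ and $\E_{m}[h\rho^{i}\kappa_{l}\,|\,\G]=0$. Since $q_{j,l}$ is $\G$-measurable and $q_{j,l}\kappa_{l}$ is integrable, $\int h\rho^{i}\kappa_{l}q_{j,l}\,dm=0$. Summing over $l$ gives $\ip{w_{j}}{h\rho^{i}}=0$.

\head{Preliminaries for statements 3 and 4.} Let $\X=[0,1]$. All norms are now taken for Lebesgue measure. Let $\chi_{1},\chi_{2},\dots$ be the Rademacher functions, that is, the binary digits of $s$ coded as $\pm1$.

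Given a sequence of bounded {\em generators}, we take as factors Lebesgue measure and, for each generator $\varphi$, the law with density proportional to $1+\|\varphi\|_{\infty}+\varphi$. Then $\mu$ is equivalent to Lebesgue measure. The densities of the factors span the same space $\mathcal{M}$ as the generators and the constant $1$. For $V\subset L^{\infty}(E)$, let $V\mathcal{M}$ be the span of the products of an element of $V$ and an element of $\mathcal{M}$. By the Hahn--Banach theorem, the family is $n$-thin if and only if $V\mathcal{M}$ is not dense in $L^{1}(E)$ whenever $E$ has positive measure and $\dim V\leq n$. We need two facts.

(a) {\em Suppose that $V\mathcal{M}$ is the sum of a finite-dimensional space and a space on which the $L^{1}(E)$ norm is equivalent to an inner product norm. Then $V\mathcal{M}$ is not dense.} Indeed, its closure is reflexive, and $L^{1}(E)$ is not.

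(b) {\em Let $V'\subset L^{\infty}(E)$ be finite-dimensional. There are $k_{0}$ and $c_{1},c_{2}>0$ such that every finite sum $F=\sum_{k\geq k_{0}}y_{k}\chi_{k}$ with $y_{k}\in V'$ satisfies}
\[
c_{1}\|\bm{y}\|\leq\|F\|_{L^{1}(E)}\leq c_{2}\|\bm{y}\|,\qquad\text{where }\|\bm{y}\|^{2}=\sum_{k}\|y_{k}\|^{2}_{L^{2}(E)}.
\]
To prove this, let $(\eta_{\alpha})$ be a basis of $V'$ that is orthonormal in $L^{2}(E)$. The Gram matrix of the functions $\eta_{\alpha}\chi_{k}$ is the identity plus the entries $\int_{E}\eta_{\alpha}\eta_{\alpha'}\chi_{k}\chi_{k'}$ with $k\neq k'$. These entries are square summable by Bessel's inequality, because the products $\chi_{k}\chi_{k'}$ with $k<k'$ are orthonormal on $[0,1]$. So $\|F\|_{L^{2}(E)}^{2}\geq\frac12\|\bm{y}\|^{2}$ when $k_{0}$ is large. Khintchine's inequality, applied to the coefficient of each $\eta_{\alpha}$, gives $\|F\|_{L^{4}(E)}\leq c_{2}\|\bm{y}\|$. Both bounds now follow from $\|F\|_{1}\leq\|F\|_{4}$ and $\|F\|_{2}^{3}\leq\|F\|_{1}\|F\|_{4}^{2}$.

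\head{Statement 3.} Take the $\chi_{k}$ as generators. By (b) with $V'=V$ and by (a), the family is thin.

Suppose that \eqref{eq:coarser} holds. Let $p$ be the density of Lebesgue measure with respect to $m$, and let $(m_{s})_{s}$ be a regular conditional distribution of $m$ given $\G$. For $m$-a.e.\ $s$, the identities \eqref{eq:coarser} hold $m_{s}$-a.e.\ and all the $q_{j,l}$ are $m_{s}$-a.e.\ constant. The functions $p\chi_{k}$ then span a space of dimension at most $L$, modulo $m_{s}$-null functions. So, $m_{s}$-a.e.\ on $\{p>0\}$, at most $L$ binary digits determine all the others. The restriction of $m_{s}$ to $\{p>0\}$ is therefore carried by a finite set.

On the other hand, repeated use of \eqref{eq:halving} with $F=1$ partitions $\X$ into $2^{N}$ sets of conditional probability $2^{-N}$, for every $N$. So $m_{s}$ is atomless for $m$-a.e.\ $s$. It follows that $m(\{p>0\})=0$, which is absurd.

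\head{Statement 4.} Write $\chi_{k,i}=\chi_{kn+i}$ for $k\geq1$ and $i\in[n]$. Take as generators
\[
\chi_{k,i}\qquad\text{and}\qquad 2^{-k}s^{k}+\sum_{i=1}^{n}s^{i}\chi_{k,i}.
\]
If $V$ is spanned by $1,s,\dots,s^{n}$, then $V\mathcal{M}$ contains all polynomials and is dense in $L^{1}[0,1]$. So the family is not $(n+1)$-thin.

Now let $V\subset L^{\infty}(E)$ have dimension at most $n$. For any $k_{1}$, the space $V\mathcal{M}$ is the sum of a finite-dimensional space and the space of finite sums
\[
F=\sum_{k\geq k_{1}}\Big(2^{-k}s^{k}d_{k,0}+\sum_{i=1}^{n}y_{k,i}\,\chi_{k,i}\Big),\qquad y_{k,i}=d_{k,i}+s^{i}d_{k,0},\qquad d_{k,0},\dots,d_{k,n}\in V.
\]
The linear map $(d_{0},\dots,d_{n})\mapsto(d_{i}+s^{i}d_{0})_{i\in[n]}$ is injective on $V^{n+1}$. Otherwise, $V$ would contain $d_{0},sd_{0},\dots,s^{n}d_{0}$ for some $d_{0}\neq0$, and these $n+1$ functions are linearly independent.

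Since $V$ is finite-dimensional, injectivity gives a constant $c_{3}$ with $\|d_{k,0}\|_{\infty}\leq c_{3}\|\bm{y}\|$ for all $k$. The terms $2^{-k}s^{k}d_{k,0}$ therefore have total $L^{1}(E)$ norm at most $2^{1-k_{1}}c_{3}\|\bm{y}\|$. Apply (b) with $V'=V+sV+\dots+s^{n}V$. For large $k_{1}$, the norm $\|F\|_{L^{1}(E)}$ is equivalent to $\|\bm{y}\|$, and (a) shows that the family is $n$-thin. \qed

\section{Proof of Lemma~\ref{lem:relaxed}.}\label{app:relaxed}
\head{Statement 1.} The function
\[
(s,\sigma)\mapsto\sum_{i}\Big(\max_{a^{i}\in\A^{i}}g^{i}(s,(a^{i},\sigma^{-i});v)-g^{i}(s,\sigma;v)\Big)
\]
is measurable in $s$ and continuous in $\sigma\in\Delta$. Its set of minimizers is $\EE(s,v)$. By the measurable maximum theorem \citep[Theorem 18.19]{AB}, $\EE(\cdot,v)$ is a measurable compact-valued correspondence with a measurable selection.

By Carath\'eodory's theorem, each point of $\conv\NN(s,v)$ is a convex combination of $n+1$ points of $\NN(s,v)$. Filippov's implicit function theorem \citep[Theorem 18.17]{AB}, applied to the product of the simplex and $\EE(s,v)^{n+1}$, makes the weights and the equilibria measurable in $s$. On the exceptional null set, use any measurable selection and constant weights.

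\head{Statement 2.} Let $\X_{a}=\X\setminus\X_{c}$. The set $\V\times\Delta^{\X_{a}}$ is convex, compact and metrizable. Let $\Phi(v,\sigma)$ be the set of pairs $(v',\sigma')$ in it such that:
\begin{itemize}
\item $v'(s)\in\conv\NN(s,v)$ for a.e.\ $s\in\X_{c}$;
\item for each $s\in\X_{a}$, we have $v'(s)=g(s,\sigma(s);v)$, and each $\sigma'^{\,i}(s)$ is a best reply to $\sigma^{-i}(s)$ in $\Gamma(s,v)$.
\end{itemize}
This set is convex. It is nonempty by statement 1 and because $|g^{i}|\leq C$.

We check that $\Phi$ has a closed graph. Let $(v_{k},\sigma_{k})\to(v,\sigma)$ and $(v'_{k},\sigma'_{k})\to(v',\sigma')$, with $(v'_{k},\sigma'_{k})\in\Phi(v_{k},\sigma_{k})$. The $v_{k}$ are uniformly bounded, so their integrals converge against every element of $L^{1}(\mu)$, uniformly on norm-compact sets. For fixed $s$, the set $\{P_{sa}\;|\;a\in\A\}$ is norm compact. Hence $g(s,\cdot\,;v_{k})\to g(s,\cdot\,;v)$ uniformly.

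On $\X_{a}$, weak convergence implies pointwise convergence, so the second condition passes to the limit. For the first condition, fix $s$ and $\delta>0$. Limits of Nash equilibria of the games $\Gamma(s,v_{k})$ are Nash equilibria of $\Gamma(s,v)$. So for large $k$, the set $\conv\NN(s,v_{k})$ lies within distance $\delta$ of $\conv\NN(s,v)$. By Mazur's lemma, after passing to a subsequence, some convex combinations of the tails $(v'_{l})_{l\geq k}$ converge a.e.\ to $v'$. Therefore $v'(s)\in\conv\NN(s,v)$ for a.e.\ $s\in\X_{c}$.

By the Kakutani--Fan--Glicksberg theorem, $\Phi$ has a fixed point $(v,\sigma)$. For each $s\in\X_{a}$, the profile $\sigma(s)$ is then a Nash equilibrium of $\Gamma(s,v)$ with payoff $v(s)$. So $v$ has the required properties. \qed

\end{document}
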